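# Every caustic of a point on a convex surface has at least four cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first conjugate locus of a generic point on a convex surface has at least four cusps. We prove the same for the n-th conjugate locus, for every n. This was previously known only for surfaces close to the round sphere. Our theorem applies to every Riemannian or Finsler metric on the 2-sphere, and also to focal loci of simple closed curves. It follows from a four-cusp theorem for Legendrian isotopies that counts only the cusps of one prescribed Maslov index.

## 1. Introduction

Let $M=S^2$ carry a smooth Riemannian or strongly convex Finsler metric. A *source* is either a point or a smooth simple closed curve with a chosen side. Let $\gamma_\theta(t)$, $\theta\in S^1$, be the unit speed geodesics leaving the point, or leaving the curve normally on the chosen side. Let $R_n(\theta)\in(0,\infty]$ be the $n$-th positive zero of the Jacobi field $\partial_\theta\gamma_\theta(t)$. The function $R_n$ is smooth where it is finite, and it is finite everywhere if the curvature is positive.

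The *$n$-th caustic* is the curve $\Gamma_n(\theta)=\gamma_\theta(R_n(\theta))$. Since $\Gamma_n'=R_n'\,\dot\gamma_\theta$, its singular points are the critical points of $R_n$. As is customary, we call them *cusps*. Nondegenerate critical points give semicubical cusps; see [W].

### Previous results

Consider a generic point source on a convex surface.

- For $n=1$ there are at least four cusps. Blaschke [Bl] attributes this to Carathéodory, and Waters [W] gives a recent proof. Itoh and Kiyohara [IK] proved Jacobi's statement that on an ellipsoid there are exactly four.
- For higher $n$, Arnold [A1, A2] obtained four cusps by Sturm theory for sufficiently small perturbations of the round sphere, with smallness depending on $n$. See also Vassiliev [V]. Sinclair [Si] gave numerical evidence for ellipsoids.

The case of arbitrary convex surfaces and $n\ge2$ goes back to Arnold. Bor and Tabachnikov [BT] note that it is open, and treat a planar billiard problem instead; see also [T]. To my knowledge it has remained open, even for $n=2$.

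### The new result

**Theorem 1.** *For every metric on $S^2$, every source and every $n\ge1$, one of the following holds.*

1. *$R_n$ is a finite constant, and $\Gamma_n$ is a single point.*
2. *There are $t>0$ and cyclically ordered $\theta_1,\dots,\theta_4$ such that*
$$R_n(\theta_1),\,R_n(\theta_3)<t<R_n(\theta_2),\,R_n(\theta_4).$$

In case 2, $R_n$ has at least two local minima. If it is finite, it also has at least two local maxima. Hence:

**Corollary.** *On a smooth sphere of positive curvature, every caustic of every point, and of every simple closed curve, is either a single point or has at least four cusps.*

The bound is attained for every $n$ by a curve with four vertices on the round sphere. We do not address whether the higher caustics on an ellipsoid have *exactly* four cusps.

### Method

We start from the idea of the third proof in [BT]: however complicated a beam becomes, its wave front is still Legendrian isotopic to a point source, and this forces cusps. In [BT] the rays are straight lines, so one can apply the four-vertex theorem of Chekanov and Pushkar [CP].

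On a general surface that theorem does not apply. The four-cusp theorem for front eversions ([CP]; see also [G2]) is not sufficient either. It counts all cusps of a front, and one front can meet several caustics. We prove a version that isolates a single Maslov index (Theorem 2). Its main ingredient is a new vanishing theorem for rigid sheaves (Theorem 4).

Several ideas are borrowed. Using sheaf quantization for cusp problems, and cutting and regluing sheaves along circles, is due to Guillermou [G1, G2]. The graph in §5.5 is a relative of the rulings of [CP]. The rigidity of cohomology sheaves is a form of Mukai's lemma [Mu]. The open orbit argument in §5.7 is standard for quiver representations.

## 2. Graded Legendrian unknots

Let $S^*M$ be the contact manifold of cooriented contact elements. An *unknot* is a Legendrian knot $\Lambda\subset S^*M$ that is Legendrian isotopic to a fibre. Its *front* is its projection to $M$.

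We call $\Lambda$ *generic* if the singularities of its front are finitely many semicubical cusps and transverse double points of smooth branches. An arbitrarily $C^\infty$-small contact isotopy makes $\Lambda$ generic.

Use the round metric to frame the contact plane at a unit covector $\xi$. Let $X_v$ be the vertical vector turning $\xi$ towards $\xi^\perp$, and let $X_h$ be the horizontal lift of $\xi^\perp$. The tangent line of $\Lambda$ is spanned by
$$\sin(\pi m)X_h+\cos(\pi m)X_v,\qquad m\in\mathbb R/\mathbb Z .$$
On an unknot, $m$ lifts to a continuous function $m:\Lambda\to\mathbb R$, which we call a *grading*. Gradings are continued continuously along isotopies. The front fails to be immersed exactly where $m\in\mathbb Z$.

The round geodesic flow $\rho_t$ adds $t/\pi$ to $m$, and $\rho_\pi$ takes fibres to fibres. So every graded unknot is isotopic to a fibre with $m\equiv0$.

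**Theorem 2.** *Let $(\Lambda_t,m_t)$, $0\le t\le1$, be an isotopy of graded unknots. Let $n$ be an integer with $m_0<n<m_1$ everywhere. Then one of the following holds.*

1. *Some $\Lambda_t$ is a fibre with $m_t\equiv n$.*
2. *There is a nonempty open interval of times $t$ on which, whenever $n$ is a regular value of $m_t$, the equation $m_t=n$ has at least four solutions.*

## 3. The sheaf of a graded unknot

Put $k=\mathbb C$. We use the notation of [KS]. In particular, $k_Z$ is the constant sheaf on a locally closed set $Z$, extended by zero, and $k_q$ is a skyscraper sheaf. We write $SS^\infty(F)\subset S^*M$ for the microsupport at infinity. For an open domain $U$ with smooth boundary, $SS^\infty(k_U)$ is the outward conormal.

### 3.1. Quoted results

By Guillermou–Kashiwara–Schapira [GKS, §§3–4], a contact isotopy $\varphi_t$ of $S^*M$ induces autoequivalences $\hat\varphi_t$ of $D^b(k_M)$. They are given by a kernel on $M\times M\times\mathbb R$. By uniqueness of this kernel, they are compatible with composition, concatenation and reparametrization of isotopies. They have the following properties.

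**(Q1)** $SS^\infty(\hat\varphi_tF)=\varphi_t(SS^\infty F)$, and $R\Gamma(M,\hat\varphi_tF)\cong R\Gamma(M,F)$ naturally in $F$.

**(Q2)** If base points move with speed at most $c$, then $\hat\varphi_t^{\pm1}$ enlarge supports by a distance at most $c|t|$. Indeed, at greater distance from the diagonal the kernel is locally constant and vanishes at $t=0$. The inverse kernel has the transposed support.

**(Q3)** If the contact Hamiltonian is nonnegative, as it is for geodesic flows, then for $t\ge0$ there is a morphism $F\to\hat\varphi_tF$ inducing an isomorphism on $R\Gamma(M,\cdot)$.

**(Q4)** If $B$ is the open disc of small radius $\varepsilon$ about $q$, then $\hat\rho_\varepsilon k_q=k_B[2]$ and $\hat\rho_{-\varepsilon}k_q=k_{\bar B}$.

Call $G$ *adapted* to $(\Lambda,m)$ if $G=\hat\varphi_1(k_q[-1])$ for a contact isotopy taking the fibre over $q$, graded by $0$, to $(\Lambda,m)$. Every graded unknot has an adapted complex, and
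$$R\Gamma(M,G)=k[-1],\qquad \operatorname{Ext}^1(G,G)=0. \tag{1}$$

We also need the standard local description of such a complex.

**(L)** If $\Lambda$ is generic, then $G$ is constructible with finite-dimensional stalks. Every $x\in M$ has a disc neighbourhood $U$ with a distinguished triangle
$$(G_x)_U\to G|_U\to Q\xrightarrow{+1},$$
where $(G_x)_U$ is the constant complex and $Q$ is as follows.

- Off the front, $Q=0$.
- If one or two smooth branches pass through $x$, then $Q=\bigoplus_i k_{H_i}[e_i]$. Here $H_i$ is the open half-disc whose outward conormal is the $i$-th branch, and $e_i=\lceil m\rceil$ on that branch.
- At a cusp with $m=j$, $Q=k_W[j]$. Here $W$ is the thin wedge of the cusp, including exactly one of its edges and excluding the tip.

To locate (L) in the literature, note that along the defining isotopy the complexes form a simple sheaf on $M\times\mathbb R$ along a Legendrian cylinder [KS, §7.5]. Its stalks change by rank one across each sheet, so they stay finite-dimensional. The shapes of $Q$ are the local models of [STZ, §3], applied to a complex with zero stalk at $x$.

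By [KS, Prop. 7.5.6], the shift of a simple sheaf changes along a path by the Maslov index of that path. Here this is the signed number of passages of $m$ through $\mathbb Z$. Property (Q4) fixes the sign and the constant: it gives $e=1$ for $0<m<1$, and $e=0$ for $-1<m<0$. Finally, $k_W[j]$ has $e=j$ on its open edge and $e=j+1$ on its closed edge.

### 3.2. Tame sheaves

Call a sheaf $K$ on a surface *tame* if, on a disc $U$ around each point, it is the direct sum of a constant sheaf of finite rank and at most one of the following:

1. $k_H$, with $H$ an open or closed half-disc bounded by a smooth arc;
2. $k_{H_1}\oplus k_{H_2}$, for two such half-discs with transverse arcs (a *crossing*);
3. $k_S$, with $S$ an open or closed curvilinear sector of angle in $(0,\pi)$ (a *corner*);
4. $k_W$, with $W$ a wedge as in (L) (a *cusp*).

The bounding arcs are the *edges* of $K$. An edge is *closed* or *open* according as it is included in the set or not.

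The Krull–Schmidt theorem holds for these sheaves on compact surfaces and on the discs $U$, since the endomorphism algebras are finite-dimensional. So direct summands of tame sheaves are tame. The dual $K^\vee=R\mathcal Hom(K,k)$ is also a tame sheaf, with the same cusps and with open and closed edges exchanged.

Call $K$ *rigid* if $H^1(M,\mathcal End\,K)=0$.

**Lemma 3.** *Let $G$ be adapted to a generic $(\Lambda,m)$. Each cohomology sheaf $\mathcal H^j=\mathcal H^j(G)$ is tame and rigid. Its edges lie on branches with $\lceil m\rceil\in\{-j,1-j\}$. Its cusps are the cusps of the front with $m=-j$.*

*Proof.* In (L), $G|_U$ is determined by the connecting morphism $Q\to(G_x)_U[1]$, and $G_x$ is the sum of its shifted cohomology groups. At a cusp this morphism vanishes, because $R\mathrm{Hom}(k_W,k_U)=0$.

Otherwise the morphism is given by vectors $a_i\in H^{1-e_i}(G_x)$.

- A zero vector gives a summand $k_{H_i}[e_i]$.
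- Linearly independent nonzero vectors give summands $k_{U\setminus H_i}[e_i-1]$.
- Two proportional nonzero vectors, with $e_1=e_2=e$, give a summand whose cohomology sheaves are $k_{H_1\cap H_2}$ in degree $-e$ and $k_{U\setminus(H_1\cup H_2)}$ in degree $1-e$.

The remaining summands are constant. This proves everything except rigidity.

Sheaves constructible for a triangulation of a surface have no $\operatorname{Ext}^p$ for $p>2$. Indeed, Ext is computed in representations of the face poset [KS, §8.1], whose chains have length at most two. So in the spectral sequence
$$E_2^{p,q}=\bigoplus_j\operatorname{Ext}^p(\mathcal H^j,\mathcal H^{j+q})\Rightarrow\operatorname{Ext}^{p+q}(G,G)$$
the term $E_2^{1,0}$ survives. It vanishes by (1). Finally, $H^1(M,\mathcal End\,\mathcal H^j)$ injects into $\operatorname{Ext}^1(\mathcal H^j,\mathcal H^j)$. ∎

**Theorem 4.** *A rigid tame sheaf $K$ on $S^2$ with at most two cusps has $H^1(S^2,K)=0$.*

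We prove this in §5. The bound is sharp: the constant sheaf on the region bounded by an astroid, with alternately open and closed edges, is rigid and has $H^1=k$.

## 4. Proofs of Theorems 1 and 2

Let $G$ be adapted to $(\Lambda,m)$. Call $G$ *early* if for every $\varepsilon>0$ there is a morphism $G\to P$ that induces an isomorphism on $R\Gamma(M,\cdot)$, where the support of $P$ has diameter less than $\varepsilon$. Call $G$ *late* if the same holds with morphisms $P\to G$.

**Lemma 5.**

**(a)** *Let $\psi^j$ be contact isotopies whose speeds tend to zero. If every $\hat\psi^j_1G$ is early, then $G$ is early. The same holds for late.*

**(b)** *Suppose $0$ is a regular value of $m$ with at most two preimages. Then $G$ is early or late. It is early if $m<0$ everywhere, and late if $m>0$ everywhere.*

**(c)** *If $G$ is both early and late, then $\Lambda$ is a fibre and $m\equiv0$.*

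*Proof.* (a) Apply the inverse functors, and use (Q1) and (Q2).

(b) Small perturbations preserve the hypotheses. By (a), after passing to a subsequence of perturbations, we may assume that $\Lambda$ is generic. Then $H^1(M,\mathcal H^0)=0$ by Lemma 3 and Theorem 4.

Let $\alpha$ generate $H^1(M,G)$. Suppose its image in $H^0(M,\mathcal H^1)$ is nonzero. Then $\alpha$ is nonzero in some stalk $G_q$. This gives a morphism $G\to k_q[-1]$ that is an isomorphism on $R\Gamma$, so $G$ is early.

Otherwise $\alpha$ comes from
$$H^1(M,\tau_{\le-1}G)\cong H^2(M,\mathcal H^{-1}).$$
The front is one-dimensional, so this group is spanned by classes supported at single points off the front. One such class maps to a nonzero multiple of $\alpha$. It gives a morphism $k_q[-1]\to G$ that is an isomorphism on $R\Gamma$, so $G$ is late.

If $m<0$, the sheaves $\mathcal H^j$ with $j\le-1$ have no edges, so they are constant. The lowest nonzero one would give $H^j(M,G)\ne0$, contrary to (1). Hence $\mathcal H^{-1}=0$, and $G$ is early.

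If $m>0$, the sheaves $\mathcal H^j$ with $j\ge1$ are constant. The highest nonzero one would give $H^{j+2}(M,G)\neq0$. Hence $\mathcal H^1=0$, and $G$ is late.

(c) Take morphisms $P\to G\to P'$ as in the definition. Their composite is nonzero, so the supports of $P$ and $P'$ meet. Along a sequence $\varepsilon\to0$, both supports therefore converge to one point $q$.

Suppose some $(q,\xi)$ is not in $\Lambda$. Take coordinates $(x,y)$ centred at $q$ with $\xi=dy$, and a bump function $\chi(x)\ge0$ with small support and $\chi(0)>0$. For small $\delta$, the upward conormals of the graphs $y=s\chi(x)$, $|s|\le\delta$, avoid $\Lambda$. The noncharacteristic deformation lemma [KS, Prop. 2.7.2] gives
$$R\mathrm{Hom}(k_L,G)=0,\qquad L=\{-\delta\chi(x)\le y<\delta\chi(x)\}.$$
But $q$ is interior to $L$. When $P$ and $P'$ are supported in the interior of $L$, the functor $R\mathrm{Hom}(k_L,\cdot)$ agrees on them with $R\Gamma(M,\cdot)$. So a nonzero isomorphism factors through zero, a contradiction.

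Hence $\Lambda$ contains the fibre over $q$, and so equals it. Thus $m\equiv j$ for some integer $j$.

If $j<0$, then $\hat\rho_\varepsilon G$ is early by (b) and late by (Q3). Its Legendrian is not a fibre, which contradicts what we have just proved. If $j>0$, then $\hat\rho_{-\varepsilon}G$ is late by (b) and early by (Q3), with the same contradiction. ∎

**Proof of Theorem 2.** Subtract $n$ from the gradings. Extend the isotopy to a contact isotopy $\varphi_t$, choose $G_0$ adapted to $(\Lambda_0,m_0)$, and put $G_t=\hat\varphi_tG_0$. By Lemma 5(b), $G_0$ is early and $G_1$ is late. *This is the only use of the inequalities on $m_0$ and $m_1$.*

By Lemma 5(a), the early times and the late times form closed subsets of $[0,1]$. If these sets meet, Lemma 5(c) gives alternative 1. Otherwise their union omits a nonempty open interval. For $t$ in that interval, if $0$ is a regular value of $m_t$, it has more than two preimages by Lemma 5(b). The number of preimages is even, so it is at least four. ∎

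**Proof of Theorem 1.** Let $h$ and $h_0$ be the norms on $T^*M$ dual to the given metric and to the round metric. Let $\varphi_t$ be the flow of $h$. Let $\Lambda_0$ be the fibre over the point, or the conormal lift of the curve. It is an unknot, and we grade it so that $0\le m_0<1$. The front of $\Lambda_t=\varphi_t\Lambda_0$ is $\theta\mapsto\gamma_\theta(t)$.

At a vertical tangent vector, the linearized flow satisfies $\frac{d}{dt}\delta x=h_{\xi\xi}\,\delta\xi$. Since $h_{\xi\xi}$ is positive definite modulo $\xi$, we have $\partial_tm_t>0$ wherever $m_t\in\mathbb Z$. It follows that $m_t(\theta)-n$ has the sign of $t-R_n(\theta)$. Moreover, $n$ is a regular value of $m_t$ exactly when $t$ is a regular value of $R_n$.

Let $G_0$ be adapted to $(\Lambda_0,m_0-n)$, and put $s_0=(n+1)\pi$. By Lemma 5(b), $G_0$ is early and $\hat\rho_{s_0}G_0$ is late. Choose $T$ with $Th\ge s_0h_0$. The isotopy $u\mapsto\varphi_{uT}\rho_{-us_0}$ has Hamiltonian
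$$(Th-s_0h_0)\circ\varphi_{uT}^{-1}\ge0 .$$
Its time-one functor takes $\hat\rho_{s_0}G_0$ to $\hat\varphi_TG_0$. By (Q3), $\hat\varphi_TG_0$ is late.

So the proof of Theorem 2 applies on $[0,T]$. Its first alternative says that $R_n$ is a finite constant. In the second alternative, Sard's theorem provides a regular value $t$ of $R_n$ in the open interval. Then $R_n-t$ changes sign at least four times. ∎

## 5. Proof of Theorem 4

Let $K$ be rigid and tame, with at most two cusps, and put $\mathcal E=\mathcal End\,K$. We cut $K$ into indecomposable pieces along circles. Rigidity will force the pieces to be joined as in a forest. It will also show that the gluing of $K$ is generic, so that we may test our claim on a simpler gluing.

### 5.1. Cutting the sphere

Choose a generic height function on $M$ with exactly two critical points, both off the edges. An *event* is a crossing, a corner, a cusp, or a tangency of an edge with a level circle. We may assume that the tangencies are nondegenerate, that edges are transverse to the levels at the other events, and that events have distinct heights.

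Cut $M$ along level circles $C_1,\dots,C_N$ containing no events. We obtain closed discs $M_0,M_N$ and closed annuli $M_1,\dots,M_{N-1}$, with $C_i=M_{i-1}\cap M_i$. Arrange that $K$ is constant on both discs, and that each annulus contains at most one event and is thin if it contains one.

Rigidity and the Mayer–Vietoris sequence give two facts.

**(R1)** The map $\bigoplus_i\operatorname{End}(K|_{M_i})\to\bigoplus_i\operatorname{End}(K|_{C_i})$, $(f_i)\mapsto(f_i-f_{i-1})$, is surjective.

**(R2)** Classes in the groups $H^1(M_i,\mathcal E)$ that agree on all the circles are zero. The same holds for the two discs bounded by a single $C_i$.

A constructible sheaf on a circle is a direct sum of indecomposable local systems and *strings* $\pi_*k_I$, where $\pi:\mathbb R\to S^1$ is the covering map and $I$ is a bounded interval [G1]. Call a string *open*, *closed* or *mixed* according as $I$ is open, closed or half-open. An open string has only $H^1=k$, a closed string has only $H^0=k$, and a mixed string has no cohomology.

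Each intersection of $C_i$ with an edge is exactly one end of exactly one string. In particular, the strings in $K|_{C_i}$ are pairwise non-isomorphic.

Decompose each $K|_{M_i}$ into indecomposable summands, called *pieces*. Decompose the restriction of each piece to each boundary circle into indecomposable summands, called its *ports*. We will make a particular choice of some ports in §5.4.

Let $Z$ be a piece on an annulus $A$, and let $C$ be a boundary circle. By Morse theory, $H^*(A,C;Z)$ depends only on the local model at the event. The local models give three kinds of pieces.

- **Neutral pieces.** Restriction of cohomology to either boundary circle is an isomorphism. This is the case if $Z$ has no event, or has a crossing, a cusp, or a corner that is not a height extremum.
- **Tips.** Here $Z=k_B$, where $B$ is a small half-disc or triangle attached to one boundary circle, and is open or closed in $A$. We have $H^1(A,Z)=0$.
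- **Holes.** Here $Z$ has a tangency, and the *complement* of the local half-disc $H$ is a small half-disc $B$ attached to one boundary circle.

For a hole, call that circle $C_+$ and the other one $C_-$, and write $Z_\pm=Z|_{C_\pm}$. Replacing the local summand $k_H$ by a constant sheaf gives a sheaf $Z^{\rm f}$, which is the pullback of $Z_-$ under a product structure on $A$. There is an exact sequence of one of two forms:
$$0\to Z\to Z^{\rm f}\xrightarrow{\ \ell\ }k_B\to0\qquad(\text{open edge},\ B\text{ closed}), \tag{2}$$
$$0\to k_B\xrightarrow{\ v\ }Z^{\rm f}\to Z\to0\qquad(\text{closed edge},\ B\text{ open in }A). \tag{3}$$
Since $Z$ is indecomposable:

**(I)** The map $\ell$ or $v$ has a nonzero component on every port in $Z_-$. Otherwise the pullback of that port would split off from $Z$.

Each annulus $A$ has at most one non-neutral piece. The list therefore shows that its boundary circles can be named $C',C''$ so that
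$$H^*(A,C';K)=0,\quad \dim H^*(A,C'';K)\le1, \tag{4}$$
and so that the same holds for $K^\vee$ with $C'$ and $C''$ exchanged.

### 5.2. All local systems on the circles are constant

Let $\eta$ generate the first integral cohomology of the sphere minus the two critical points. We use the same letter for its restrictions. An endomorphism $f$ of $K$ on a circle or annulus gives a class $\eta f\in H^1(\mathcal E)$.

Let $C$ be one of the circles, and let $a_Y$ be the multiplicity of an indecomposable local system $Y$ in $K|_C$. Reduction modulo the radical gives a surjection
$$\operatorname{End}(K|_C)\to\prod_Y\operatorname{Mat}_{a_Y}(k),\qquad f\mapsto\bar f .$$

**Lemma 6.** *The class $\eta f$ vanishes if and only if $\bar f=0$.*

*Proof.* Consider the matrix entries of $f$ separately. For a string $Y=\pi_*k_I$, the unit $k_C\to\mathcal End\,Y$ factors through $\pi_*k_{\bar I}$, which has no $H^1$. So $\eta$ kills every entry to or from a string.

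For local systems $Y,Y'$, the space $H^1(C,\mathcal Hom(Y,Y'))$ is dual to $\operatorname{Hom}(Y',Y)$, with $\langle\eta f,f'\rangle=\operatorname{tr}(f'f)$. If the entry $f$ is not an isomorphism, every $f'f$ is nilpotent and has trace zero. If it is an isomorphism, $f'=f^{-1}$ gives a nonzero trace. ∎

**Lemma 7.** *Let $D$ be a disc or annulus made of consecutive $M_i$, and let $C$ be a component of $\partial D$. Let $F$ be a summand of $K|_D$ that has no locally constant summand. Let $e\in\operatorname{End}(F|_C)$ be the projector onto all copies of an indecomposable local system $Y$ in a decomposition of $F|_C$. Then some class in $H^1(D,\mathcal End\,F)$ restricts to $\eta e$ on $C$ and to zero on $\partial D\setminus C$.*

*Proof.* By Lemma 6, $\eta e$ does not depend on the decomposition. So we may assume that $F$ is indecomposable.

For an interior point $x$ off the edges and $a\in\operatorname{End}(F_x)$, let
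$$[a]_x\in H^2(D,\partial D;\mathcal End\,F)$$
be $a$ times the local orientation class at $x$. If $a$ is a section of $\mathcal End\,F$ over a connected open set, then $[a]_x$ is independent of $x$ in that set. The obstruction to the required extension is $\pm[e]_x$, for $x$ in a collar of $C$. We show that every linear functional $\tau$ on this $H^2$ kills it.

Define $f_x\in\operatorname{End}(F_x)$ by
$$\operatorname{tr}(f_xa)=\tau[a]_x\quad\text{for all }a .$$
The maps $f_x$ are locally constant off the edges. Near an ordinary edge point, $F$ is described by a generization map $u:F_x\to F_y$ between stalks on the two sides. For every $w:F_y\to F_x$, the pair $(wu,uw)$ is a local endomorphism of $F$. Hence $\operatorname{tr}(f_xwu)=\operatorname{tr}(f_yuw)$ for all $w$, which means $uf_x=f_yu$.

Thus the $f_x$ define an endomorphism of $F$ away from crossings, corners and cusps. In each local model, the morphisms between summands are the same on the disc as on the punctured disc. So we obtain $f\in\operatorname{End}(F)$.

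Since $F$ is indecomposable, $f$ is a scalar $\lambda$ plus a nilpotent. The number $\tau[\mathrm{id}]_x=\lambda\dim F_x$ is independent of $x$. But $F$ has an edge, across which its rank changes. Therefore $\lambda=0$.

So $f$ is nilpotent, and so is its image in the matrix algebra belonging to $Y$. It follows that $efe$ is nilpotent on $C$. Hence $\tau[e]_x=\operatorname{tr}(f_xe_x)=0$. ∎

Suppose a nonconstant indecomposable local system $Y$ occurs in $K|_{C_i}$. Apply Lemma 7 to the nonconstant part of $K$ on each of the two discs bounded by $C_i$. By Lemma 6, the resulting classes have the same nonzero restriction to $C_i$. This contradicts (R2).

**Hence every port is a string or a constant sheaf of rank one.**

### 5.3. Labelling the constant ports

For a sheaf $F$ on a connected space, put
$$V(F)=\operatorname{Hom}(k,F)\big/\{u: vu=0\text{ for all }v\in\operatorname{Hom}(F,k)\}.$$
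This is the multiplicity space of the constant summand of $F$. Put $V_i=V(K|_{C_i})$. The element $\bar f$ of Lemma 6 is now just the induced endomorphism of $V_i$.

Let $A$ be one of the annuli, with $C',C''$ as in (4) and multiplicity spaces $V',V''$. Restriction gives isomorphisms
$$\operatorname{Hom}(k,K|_A)\cong\operatorname{Hom}(k,K|_{C'}),\qquad \operatorname{Hom}(K|_A,k)\cong\operatorname{Hom}(K|_{C''},k). \tag{5}$$
The restriction maps to the opposite circles have cokernels of dimension at most one. By (5), extending a section from $C'$ and restricting it to $C''$ defines a linear map $\sigma:V'\to V''$.

Write $K|_A=k^s\oplus F$, where $F$ has no constant summand. By §5.2, it has no locally constant summand either. All composites $k\to F\to k$ vanish. Hence
$$V'=k^s\oplus V(F|_{C'}),\qquad V''=k^s\oplus V(F|_{C''}),\qquad \sigma=\mathrm{id}\oplus0 .$$
More precisely, morphisms $k\to F$ induce zero on the multiplicity spaces over $C''$, and morphisms $F\to k$ induce zero over $C'$. The bound on cokernels then shows that $V(F|_{C'})$ and $V(F|_{C''})$ each have dimension at most one.

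The spaces $V_1,\dots,V_N$ and the maps $\sigma$ form a representation of a quiver of type $A_N$. By Gabriel's theorem, it is a direct sum of interval representations.

**Lemma 8.** *Each of these intervals contains $1$ or $N$.*

*Proof.* Otherwise the projector onto that summand is a nonzero endomorphism $(\epsilon_i)$ with $\epsilon_1=\epsilon_N=0$. By Lemma 6, it defines classes $\eta\epsilon_i\in H^1(C_i,\mathcal E)$, not all zero. By (R2), it suffices to extend these classes over every annulus.

Commutation with $\sigma$ means that
$$\epsilon'=\begin{pmatrix}a&0\\ b'&c'\end{pmatrix},\qquad \epsilon''=\begin{pmatrix}a&b''\\0&c''\end{pmatrix}.$$
By (5), the blocks $a,b',b''$ are induced by morphisms $k^s\to k^s$, $k^s\to F$ and $F\to k^s$ on $A$. The second induces zero on $V''$, and the third induces zero on $V'$. Multiplying these morphisms by $\eta$ accounts for those three blocks. The blocks $c',c''$ are scalars, and Lemma 7 with $Y=k$ accounts for each of them. ∎

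In the annulus $M_i$, the number $s$ of constant pieces is the rank of $\sigma$. This equals the number of intervals containing both $i$ and $i+1$. Label the constant pieces, and their ports, by those intervals. Label the other constant ports, including those of the two discs, by the remaining intervals. We do this so that, on each side of $C_i$, the constant ports correspond bijectively to the intervals containing $i$.

By Lemma 8, **the ports with a given label are joined to one of the two discs by a chain of constant pieces.**

### 5.4. Lifting pieces without constant ports

Let $Z$ be a piece on an annulus $A$, all of whose ports are strings. By Lemma 6, $\eta\,\mathrm{id}_Z$ vanishes on $\partial A$. By (R2), it vanishes on $A$.

Let $\pi:\tilde A\to A$ be the universal cover. Represent $\eta$ by the integer Čech cocycle $n_{ab}$ of this cover. Then $n_{ab}\,\mathrm{id}_Z=f_a-f_b$ for some local endomorphisms $f_a$ of $Z$. After adding sheet numbers, these glue to an endomorphism $f$ of $\pi^{-1}Z$ which a generator of the deck group takes to $f+1$.

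Let $\tilde Z$ be the sum of the generalized eigensheaves of $f$ whose eigenvalues have real part in $[0,1)$. Then $\pi^{-1}Z$ is the direct sum of the translates of $\tilde Z$. Since $Z$ is constructible of finite rank, $\tilde Z$ has compact support, and $Z=\pi_*\tilde Z$.

We choose the ports of $Z$ to be the direct images of interval summands of $\tilde Z$ on the two boundary lines.

### 5.5. The forest

Define a graph $\mathcal T$ whose vertices are the pieces. Each string on $C_i$ occurs as a port of exactly one piece on each side of $C_i$. It defines a *link* of $\mathcal T$ joining those two pieces.

**Lemma 9.** *The graph $\mathcal T$ is a forest. Its mixed links, if there are any, form a single path.*

*Proof.* Choose an end of each string $Y$. The generization map at that end has a one-dimensional kernel or cokernel. An endomorphism $f$ of $K|_{C_i}$ acts on this line by a scalar $\lambda_Y(f)$. These scalars can be prescribed independently, using diagonal endomorphisms.

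If $f$ is defined on $M_i$ and $Y$ is a port of the piece $Z$, then $\lambda_Y(f)$ is the unique eigenvalue of the diagonal entry $f_{ZZ}$. So it is the same for all string ports of $Z$. Thus (R1) implies that the coboundary map $C^0(\mathcal T;k)\to C^1(\mathcal T;k)$ is surjective. Hence $\mathcal T$ has no cycles.

Next follow the edges of a piece $Z$ straight through crossings and around corners and cusps. They form arcs with both ends on the boundary. An arc changes between open and closed only at a cusp. So the number of closed string ends of $Z$ is odd exactly when $Z$ has a cusp. This number has the same parity as the number of mixed ports of $Z$.

The subforest of mixed links therefore has at most two vertices of odd degree. It is empty or a path. ∎

### 5.6. Cohomology classes on one piece

A class $\xi\in H^1(M_i,Z)$ has a *component* in $H^1(Y)$ for each port $Y$ of $Z$.

**Lemma 10.** *Suppose $\xi\ne0$ and its components on all constant ports vanish. Then some component of $\xi$ is nonzero. If exactly one is nonzero, then $Z$ has a mixed port.*

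*Proof.* The piece lies on an annulus and is not a tip. The first claim follows from (4).

Suppose that exactly one component is nonzero and that no port is mixed. On a neutral piece, $\xi$ would be nonzero on both boundary circles. So $Z$ is a hole. Write $\xi_\pm$ for the restrictions of $\xi$ to $C_\pm$.

All edges of $Z$ except the tangent one run across $A$. Since no port is mixed, $Z_+$ and $Z_-$ have equally many open strings in case (3), and equally many closed strings in case (2).

*Case (3).* Here $H^*(A,k_B)=0$, so $H^1(A,Z)\cong H^1(Z_-)$. Hence $\xi_-\neq0$ and $\xi_+=0$. Restricting (3) to $C_+$ gives an exact sequence
$$k=H^1(k_{B\cap C_+})\xrightarrow{\ v\ }H^1(Z_-)\to H^1(Z_+)\to0 .$$
So $\xi_-$ spans the image of $v$, and $\dim H^1(Z_+)<\dim H^1(Z_-)$.

By (I), the image of $v$ has a nonzero component on every constant port in $Z_-$. So $Z_-$ has no constant port, and $\dim H^1(Z_-)$ is its number of open strings. Since $Z_+$ has equally many, $\dim H^1(Z_+)\ge\dim H^1(Z_-)$. This is a contradiction.

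*Case (2).* Here $H^*(A,Z)\cong H^*(Z_+)$. Hence $\xi_+\ne0$ and $\xi_-=0$. So $\xi$ is a nonzero multiple of $\delta(1)$, where $\delta:H^0(k_B)\to H^1(A,Z)$ is the connecting map.

In particular, $\ell$ vanishes on $H^0(A,Z^{\rm f})$. By (I), $Z_-$ has no constant port. It also follows that $\dim H^0(Z_+)=\dim H^0(Z_-)$. Both sides have equally many closed strings, so $Z_+$ has no constant port either.

By §5.4, we may therefore replace $Z$ by $\tilde Z$. It has a single hole, and $\xi$ is again a nonzero multiple of the corresponding $\delta(1)$. On the boundary line covering $C_+$, sequence (2) becomes
$$0\to\tilde Z_+\to\tilde Z_-\to k_{[x_1,x_2]}\to0,$$
and $\tilde Z_-$ is locally constant near $[x_1,x_2]$. The sheaf $\tilde Z_+$ has two distinct interval summands $k_{(a,x_1)}$ and $k_{(x_2,b)}$.

Divide the first two terms of the sequence by all summands of $\tilde Z_+$ other than $k_{(a,x_1)}$. The middle term becomes an extension of $k_{[x_1,x_2]}$ by $k_{(a,x_1)}$ that is locally constant near $x_1$. So it is $k_{(a,x_2]}$, which has no cohomology. Hence $\delta(1)$ has a nonzero component on $k_{(a,x_1)}$. By symmetry, it also has one on $k_{(x_2,b)}$. This gives two nonzero components, a contradiction. ∎

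### 5.7. Regluing

For $g=(g_i)\in\prod_i\operatorname{End}(K|_{C_i})$, define
$$d_g:\bigoplus_iH^1(M_i,K)\to\bigoplus_iH^1(C_i,K),\qquad (d_g\xi)_i=\xi_i|_{C_i}-g_i\big(\xi_{i-1}|_{C_i}\big).$$

**Some $d_g$ is injective.** Let $g_i$ carry each port from the side of $M_{i-1}$ isomorphically onto the matching port from the side of $M_i$. Here *matching* means the same string, or the constant port with the same label. Suppose $d_g\xi=0$. Then the components of $\xi$ on two matching ports are both zero or both nonzero.

The classes $\xi_0$ and $\xi_N$ vanish, since $K$ is constant on the discs. A class on a constant annular piece vanishes on one port exactly when it vanishes on the other. By the chains of §5.3, $\xi$ therefore vanishes on all constant ports.

Suppose $\xi\ne0$. By Lemma 10, the links of $\mathcal T$ that carry nonzero components form a nonempty subforest. Choose two leaves $Z,Z'$ of one of its trees. By Lemma 10, both have a mixed port. By Lemma 9, they are joined by a path of mixed links.

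They are also joined by a path of links carrying nonzero classes. Those links are not mixed, since mixed strings have no cohomology. This contradicts the uniqueness of paths in a forest. Thus $d_g$ is injective.

**The map $d_{\mathrm{id}}$ is injective.** The set of $g$ with $d_g$ injective is Zariski open and nonempty, so it is dense. It is invariant under the action
$$g_i\mapsto a_i\,g_i\,a_{i-1}^{-1}$$
of the group $\prod_i\operatorname{Aut}(K|_{M_i})$. By (R1), the orbit map of $g=\mathrm{id}$ has surjective differential. So this orbit contains an open set, and it meets the dense invariant set. Hence $d_{\mathrm{id}}$ is injective.

**Conclusion.** Every $\alpha\in H^1(M,K)$ now restricts to zero on every $M_i$. The sheaf $K^\vee$ is tame, has the same cusps as $K$, and is rigid by biduality. So the same is true of every $\beta\in H^1(M,K^\vee)$.

Let $M_{\rm ev}$ and $M_{\rm odd}$ be the disjoint unions of the $M_i$ with even and odd $i$. Then $\alpha$ lifts to $H^1(M,M_{\rm ev};K)$, and $\beta$ lifts to $H^1(M,M_{\rm odd};K^\vee)$. Since $M_{\rm ev}\cup M_{\rm odd}=M$, their cup product in $H^2(M,k)$ is zero. This pairing is perfect by Poincaré–Verdier duality. Therefore $H^1(M,K)=0$. ∎
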